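# Recurrent cascades and unbounded almost periodic solutions for the cubic NLS on $\mathbb T^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing cubic Schrödinger equation on the square torus, without external parameters. For every $s>1$ we construct an invariant probability measure on $H^s$ for which almost every solution is unbounded in $H^s$, recurrent in $H^s$, and almost periodic in all lower Sobolev spaces. We also obtain quasi-periodic solutions whose $H^s$ norm oscillates forever between an arbitrarily small and an arbitrarily large value. The main step is to attach a resonant chain of modes to a KAM torus in such a way that the result is again a KAM torus.

## 1. Introduction and main results

The equation
$$i\partial_tu=-\Delta u+|u|^2u,\qquad x\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2,\tag{1.1}$$
is globally well posed in $H^s$ for $s\ge1$ [B93], and its solutions are bounded in $H^1$. Two kinds of long time behaviour have been studied in detail.

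The first is quasi-periodic motion. KAM tori were constructed in [EK] in the presence of a convolution potential, and in [GXY, PP, W] for (1.1) itself.

The second is the growth of $H^s$ norms, $s>1$. Bourgain [B00] asked whether these norms can be unbounded. Growth by an arbitrary finite factor was proved in [CKSTT]; see also [GK, GHHMP]. Recently Chen [C1] answered Bourgain's question by constructing, for every $s>1$, solutions with $\|u(t)\|_{H^s}\to\infty$. Smooth examples with the optimal growth exponent are announced in [C2].

**Recurrence and growth.** Solutions whose norm tends to infinity are transient. By Poincaré's theorem they form a null set for every invariant probability measure on $H^s$. A different picture holds for the integrable Szegő equation, whose solutions are almost periodic in the energy space, while generic smooth ones are both recurrent and unbounded in higher norms [GG].

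To our knowledge it has remained open whether (1.1) has any orbit of this kind, and even whether a quasi-periodic solution can amplify its $H^s$ norm by an arbitrarily large factor. The closest result is [HP], where quasi-periodic exchanges within a fixed cluster of modes are obtained for the quintic equation on the circle. These questions are related to the abundance of unbounded orbits. Hani [H] proposed to study it through strong instability inside a closed set of data, and did so for modified nonlinearities.

**The results.** Throughout the paper $s>1$ is fixed.

**Theorem 1.1.** *For every $\delta>0$ there is a Borel probability measure $\mathbb P$ on $H^s(\mathbb T^2)$, invariant under (1.1), with $\int\|u\|_{H^s}^2\,d\mathbb P<\delta^2$, such that for $\mathbb P$-almost every datum*
$$\limsup_{t\to\pm\infty}\|u(t)\|_{H^s}=\infty,\qquad \liminf_{t\to\pm\infty}\|u(t)-u(0)\|_{H^s}=0,\tag{1.2}$$
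*and $t\mapsto u(t)$ is Bohr almost periodic in $H^{s'}$ for every $s'<s$.*

**Theorem 1.2.** *For every $\delta>0$, equation (1.1) has an analytic quasi-periodic solution with*
$$\liminf_{t\to\pm\infty}\|u(t)\|_{H^s}<\delta,\qquad\limsup_{t\to\pm\infty}\|u(t)\|_{H^s}>1/\delta .$$

**Theorem 1.3.** *There is a closed invariant set $\mathcal F\subset H^s$, containing $0$, in which analytic quasi-periodic solutions are dense and solutions satisfying (1.2) are residual.*

We do not claim that $\mathcal F$ has interior points, and we give no rate of growth.

The three theorems follow from one perturbation statement, Proposition 2.5. We add to a KAM torus a chain of resonant rectangles at frequency $N$, with amplitude $N^{-s}$. The torus shifts the frequencies of the new modes by about $N^{-2}$. This is much larger than their interaction $N^{-2s}$, so the resonances are destroyed. However, the shift depends on the direction of the mode, and has poles in the directions orthogonal to the harmonics of the torus. We therefore first excite one very weak auxiliary mode for each mode of the chain. The resulting poles restore the wanted resonances and break the others. A KAM theorem then gives a new torus to which the same argument applies.

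Several ingredients have precedents.

- Chains of rectangles come from [CKSTT], and generic choices of sites from [GXY, PP, W].
- Adding sites successively is the method of [Pö, BGR].
- Our measure estimate uses the Töplitz property of [EK] and a version of the finite induction of [HLMP, Section 5].
- The shift $N^{-2}$ is also compensated in [C1], by harmonics of an integrable one-dimensional background.
- The invariant manifold in Appendix A is a nonlinear form of the dark states of quantum optics [BTS].

We use two arithmetic results.

**(HL)** [HL] There are $c,\delta_0>0$ such that, for large $Y$, every sector with vertex $0$ and aperture $\gamma\in[Y^{-\delta_0},1]$ contains at least $c\gamma Y^2/\log Y$ Gaussian primes of modulus at most $Y$.

**(P)** [Pi] An absolutely irreducible quadric in $\mathbb R^3$ contains $O_\varepsilon(Y^{3/2+\varepsilon})$ integer points of size at most $Y$, uniformly in its coefficients.

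## 2. Functional setting

We write $\langle\cdot\rangle$ for the average in $x$, and $M=\langle|u|^2\rangle$. We identify $\mathbb Z^2$ with $\mathbb Z[i]$; a dot denotes the real scalar product. Replacing $u(t)$ by $e^{-2iMt}u(-t)$ turns (1.1) into
$$-i\partial_tu=-\Delta u+(|u|^2-2M)u,\qquad H=\langle|\nabla u|^2+\tfrac12|u|^4\rangle-M^2.\tag{2.1}$$
We work with (2.1) until Section 9.

### 2.1 Charts

Let $S,T\subset\mathbb Z^2$ be finite and disjoint. A site $k\in S$ carries angle-action variables $(\varphi_k,y_k)$. A site $k\in T$ carries variables $(z_k,\bar z_k)$, with action $I_k=z_k\bar z_k$. The other sites are *normal*, and carry $z=(z_j,\bar z_j)_j\in\ell^1\times\ell^1$. Put $\xi=(y,I)$.

A *domain* is a complex set
$$|\operatorname{Im}\varphi|<\sigma_0,\quad|y|<\rho_S^2,\quad|z_k|,|\bar z_k|<\rho_k\ (k\in T),\quad\|z\|<\rho,$$
where $\rho$ is the smallest radius and all radii are at most $1$. We write $D(\rho)$ if $T=\emptyset$ and $\rho_S=\rho$. *Shrinking by $\delta$* means multiplying $\sigma_0$ and the radii by $1-\delta$. A bounded number of shrinkings by fixed amounts will be made without mention.

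The torus $\mathbb T^{S\cup T}$ acts by rotations. Functions decompose into components of *weight* $\ell\in\mathbb Z^{S\cup T}$, which decay exponentially in $|\ell|=\sum|\ell_k|$ on a shrunk domain. We write $[\cdot]$ for the average over rotations. A function of weight $\ell$ times a normal monomial $z^a\bar z^b$ has *type* $(\ell,m)$, where $m=a-b$.

For a finitely supported vector $L$ indexed by $\mathbb Z^2$, put
$$\mathfrak m(L)=\sum L_k,\qquad\pi(L)=\sum L_kk,\qquad\mathfrak e(L)=\sum L_k|k|^2,$$
and let $\mathbf 1_k$ denote the unit vectors. Gauge transformations and translations rotate the site $k$ by the angle $t+k\cdot x$. All our Hamiltonians are real and invariant under these symmetries, so they contain only types with $\mathfrak m(\ell+m)=0$ and $\pi(\ell+m)=0$. Such a type is *admissible* if it is nonzero and $|m|\le2$. This forces $\ell\ne0$.

**Definition 2.1 (Charts).** A *chart* is a bounded, real analytic, symplectic map $\Phi$ from a domain to the space $\ell^1\times\ell^1$ of Fourier coefficients of $(u,\bar u)$, which commutes with the symmetries and satisfies
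$$H\circ\Phi=\mathcal N+R+E,\qquad\mathcal N=h(\xi)+\sum_j\Omega_j(\xi)z_j\bar z_j,\qquad\Omega_j=|j|^2+\mu_j .$$
Here $R=O(\|z\|^3)$, the error $E$ and the sequence $(\mu_j)$ are bounded and analytic. We put $\omega=\partial_\xi h$, and call $\omega\cdot\ell+\Omega\cdot m$ the *divisor* of $(\ell,m)$.

Identities involving $\sum|j|^2z_j\bar z_j$ are understood on Taylor coefficients. By equivariance, $M\circ\Phi$ is the sum of all the actions, including the normal ones, up to a constant.

Let $Q,\bar Q,\psi_j,\psi_j^-$ be the values at $x=0$, $z=0$ of $u,\bar u,\partial_{z_j}u,\partial_{z_j}\bar u$. The values at other $x$ are obtained by translation. On these functions $\langle\cdot\rangle$ is the projection on the weights with $\pi(\ell)=0$. The following property ties the label $j$ to the Fourier mode $j$.

**(L)** For $j$ outside a finite set $\mathcal E$ one has $\psi_j=e^{f_j}$, where the $f_j$ are single valued, analytic and uniformly bounded. At real points, translations change $f_j$ by at most a constant smaller than $1/4$.

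### 2.2 Regular tori

**Definition 2.2 (Non-resonance).** A weight $\ell\neq0$ is *$(\gamma,t_0)$-non-resonant* if the following hold.

(a) $\operatorname{dist}(\omega\cdot\ell,\mathbb Z)\ge\gamma$.

(b) Every admissible type $(\ell,m)$ has divisor at least $\gamma$ in modulus.

(c) If $\mathfrak m(\ell)=1$ and $p=\pi(\ell)$, then $|\omega\cdot\ell-|p|^2-\mu_j-\mu_{j'}|\ge\gamma$ for all normal sites $j=p+tw$, $j'=p+t'iw$, where $w\in\mathbb Z^2\setminus\{0\}$, $t,t'\in\mathbb Z$ and $|t|,|t'|\ge t_0$.

**Definition 2.3 (Regular tori).** A triple $(S,Q,\omega)$ is a *regular torus* if there are charts on domains $D(\rho_\nu)$, with $\sigma_0$ fixed and $\rho_\nu\to0$, such that:

(R1) $E=O(\rho_\nu^r)$ for every $r$. Uniformly in $\nu$ and $j$, property (L) holds, and $(h'')^{-1}$ and the derivatives of order at most $4$ of $\Phi,h,\mu_j,R$ are bounded.

(R2) The functions $Q,\omega,\mu_j$ of the charts are within $O(\rho_\nu)$ of limits $Q,\omega,\mu_j$ independent of $y$. For the limit frequencies, every $\ell\ne0$ is $(c|\ell|^{-\tau},t_0)$-non-resonant, with fixed $c,\tau,t_0>0$.

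(R3) $M_0:=[|\langle Q\rangle|^2]>0$.

Let $\mathbf Q(\varphi)$ be the function $x\mapsto Q(\varphi+(k\cdot x)_{k\in S})$. Then $\mathbf Q(\varphi+\omega t)$ solves (2.1), and by (a) it is dense in the torus.

**Example 2.4.** Take $S=\{0\}$ and $u_0=\sqrt Ie^{i\varphi}$, with $I$ near a small Diophantine number. Up to cubic terms in the other modes,
$$H=-\tfrac12I^2+\sum_{j\ne0}\big(|j|^2|u_j|^2+I\operatorname{Re}(e^{-2i\varphi}u_ju_{-j})\big).$$
The Bogoliubov transformation, completed symplectically by a shift of $(\varphi,I)$, gives a chart with $E=0$, $h=-I^2/2$ and $\Omega_j=\sqrt{|j|^4+2I|j|^2}-I$. The $\psi_j$ are close to $1$ and independent of $\varphi$, and $\mu_j=O(I^2)$. The divisors are $\pm2(\Omega_j+I)$, and the expression in (c) is $-I+O(I^2)$. So this plane wave is a regular torus.

**Proposition 2.5.** *Let $(S,Q,\omega)$ be regular and let $\eta>0$. There is a regular torus $(S',Q',\omega')$, with $S'\supset S$ and angles $(\varphi,\theta)\in\mathbb T^S\times\mathbb T^{S'\setminus S}$, such that:*

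1. *$|\omega_k'-\omega_k|<\eta$ for $k\in S$, and $\sup\|\mathbf Q'(\varphi,\theta)-\mathbf Q(\varphi)\|_{H^{s-\eta}}<\eta$;*
2. *$\sup_\varphi\int\|\mathbf Q'(\varphi,\theta)-\mathbf Q(\varphi)\|_{H^s}^2\,d\theta<\eta^2$, where $d\theta$ is normalized;*
3. *$\max\|\mathbf Q'\|_{H^s}>1/\eta$.*

The proof occupies Sections 3–8.

## 3. The homological equation

We use sup norms for functions. For vector fields and displacements, each component is first divided by the size of the domain in that direction.

Let $\mathcal M=-\mathcal M$ be a set of admissible types whose divisors are at least $\gamma$ in modulus on a domain. Let $\Pi$ keep the terms of degree at most $2$ in $z$ with type in $\mathcal M$.

**Lemma 3.1.** *Consider $\mathcal N+Z+P$, where $Z$ is independent of $z$. Let $\varepsilon$ be the norm of the Taylor polynomial of degree $2$ of $P$ in $z$, and put*
$$\Theta=\gamma^{-1}\big(\rho^{-2}|P|+|X_Z|+\rho^2\sup_j|\partial_\xi\mu_j|\big).$$
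*Given $n_0\ge2$ and $0<\delta<1/2$, let $\kappa=(Cn_0/\delta)^C$, where $C$ depends only on $|S\cup T|$ and $\sigma_0$. If $\kappa\Theta\le1/2$, there is an equivariant symplectic map $\Psi$, defined on the domain shrunk by $\delta$, which transforms the Hamiltonian into $\mathcal N+Z+P'$, with*
$$|P'-P|\le\kappa\varepsilon,\qquad|\Pi P'|\le(\kappa\Theta)^{n_0}\kappa\varepsilon,\qquad|\Psi-\mathrm{id}|\le\kappa\varepsilon\gamma^{-1}\rho^{-2}.$$

*Proof.* Dividing each term of $\Pi P$ by its divisor, we find $\chi$ with
$$\{\mathcal N,\chi\}=-\Pi P+\sum_jz_j\bar z_j\{\mu_j,\chi\}.$$
For a given weight, momentum conservation determines the site in a linear term, and one site as a function of the other in a quadratic term. After shrinking by $\delta/2n_0$, Cauchy's estimates therefore give $|\chi|\le\kappa\varepsilon/\gamma$ and $|X_\chi|\le\kappa\varepsilon\gamma^{-1}\rho^{-2}$, with the normal component in $\ell^1$.

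The time one flow of $\chi$ replaces $P$ by $P-\Pi P+P_1$. The term $P_1$ consists of integrals along the flow of the last sum and of the brackets of $\chi$ with $P$, $\Pi P$ and $Z$. Thus $|P_1|\le\kappa\Theta\varepsilon$. The next step only has to remove $\Pi P_1$. We repeat $n_0$ times and enlarge $C$. ∎

**Remark 3.2.** Suppose that $Z=0$, that $\Lambda\subset T$, that the $\mu_j$ do not depend on $I_\Lambda$, and that $P=P_3+P_4+\dots$ vanishes to third order in $(z_\Lambda,z)$. Then $\Psi-\mathrm{id}$ vanishes to second order. The terms of order $3$ and $4$ of $P'$ are
$$(1-\Pi)P_3,\qquad(1-\Pi)\big(P_4+\{P_3-\tfrac12\Pi P_3,\chi_3\}\big),$$
where $\chi_3$ is the cubic part of the first generator and the bracket is taken in $(z_\Lambda,z)$.

## 4. Asymptotics of the frequencies

Consider a chart satisfying (L), and fix $K\geq1$. Let $\mathcal V_K$ consist of $1$, $i$ and the nonzero vectors $\pi(\ell)$, $|\ell|\le K$. In this section $B$ denotes a fixed power of $K+|\omega|+\max_{S\cup T}|k|+\sup_j|\psi_j^-|$, times a constant depending on the bounds for $\Phi,\mu_j,f_j$. We omit errors $O(B(e^{-cK}+\rho^{-3}|E|))$, which are uniform in $j$.

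Let $\mathcal D$ and $\mathcal P$ multiply the component of weight $\ell$ by $\omega\cdot\ell$ and $\pi(\ell)$ respectively. Put $V=2Q\bar Q-2M$, so that $\langle V\rangle=0$. Since $\partial_{z_j}M=0$ at $z=0$, differentiating (2.1) gives
$$\begin{aligned}(\mu_j+\mathcal D-2j\cdot\mathcal P-\mathcal P^2)\psi_j&=V\psi_j+Q^2\psi_j^-,\\-(2|j|^2+\mu_j+\mathcal D+2j\cdot\mathcal P+\mathcal P^2)\psi_j^-&=V\psi_j^-+\bar Q^2\psi_j.\end{aligned}\tag{4.1}$$
For $v\in\mathbb R^2$ define
$$\mathcal G(v)=\sum_{|\ell|\le K,\ \pi(\ell)\ne0}\frac{|\pi(\ell)|^2V_\ell V_{-\ell}}{4(v\cdot\pi(\ell))^2}-\frac{[Q^2\bar Q^2]}{2|v|^2}.\tag{4.2}$$
For $w\in\mathbb Z^2\setminus\{0\}$, let $\mathcal G^w$ be the same expression without the terms in which $\pi(\ell)$ is parallel or orthogonal to $w$.

**Lemma 4.1.** *If $j\notin\mathcal E$ and $|j\cdot p|\ge D\ge1$ for all $p\in\mathcal V_K$, then*
$$\mu_j=\mathcal G(j)+O(BD^{-3}),\qquad f_j-\langle f_j\rangle=O(B/D),\qquad\mathcal D\langle f_j\rangle=O(BD^{-2}).$$

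*Proof.* Reading the second equation of (4.1) weight by weight gives $\psi_j^-=-\bar Q^2\psi_j/(2|j|^2)+O(B|j|^{-3})$. The first, divided by $\psi_j$, becomes
$$\mu_j+\mathcal Df_j-2j\cdot\mathcal Pf_j-\mathcal P^2f_j-(\mathcal Pf_j)^2=V+Q^2\psi_j^-/\psi_j .$$
For $|\ell|\le K$ with $\pi(\ell)\ne0$ we get first $(f_j)_\ell=O(B/D)$, and then
$$(f_j)_\ell=-\frac{V_\ell}{2j\cdot\pi(\ell)}+O(BD^{-2}).$$
Applying $[\cdot]$ and $\langle\cdot\rangle$ to the equation proves the remaining claims. ∎

**Lemma 4.2.** *Let $j,j'\notin\mathcal E$ with $|j|,|j'|\ge D$. Assume that every $p\in\mathcal V_K$ satisfies either $j\cdot p=j'\cdot p$ or $|j\cdot p|,|j'\cdot p|\ge D$. Then $|\mu_j-\mu_{j'}|\le B/D$ at real points.*

*Proof.* We may assume that $B/D$ is small. Let $\psi,\psi',\tilde V$ be the projections of $\psi_j,\psi_{j'},V$ on the group of weights with $(j-j')\cdot\pi(\ell)=0$. By (4.1), $\psi_j-\psi=O(B/D)$ and
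$$(\mu_j+\mathcal D)\psi=(2j\cdot\mathcal P+\mathcal P^2+\tilde V)\psi+O(B/D).$$
The same holds for $j'$, with the same operator on the right. This operator is symmetric for $\langle\cdot\rangle$. Hence $F=\langle\psi\overline{\psi'}\rangle$ satisfies $(\mu_j-\mu_{j'}+\mathcal D)F=O(B/D)$.

By (L), $|Fe^{-f_j-\overline{f_{j'}}}-1|<0.9$. So $F$ is bounded away from zero and has a periodic logarithm. Divide by $F$ and use $[\mathcal D\log F]=0$. ∎

## 5. The KAM scheme

**Proposition 5.1.** *Given $d$ and $C_1$, there are $r_0=r_0(d)$ and $K_0=K_0(d,C_1)$ with the following property. Consider a family of charts on $D(\rho)$, with $\rho\to0$, $|S|=d$ and $\sigma_0$ fixed, such that:*

- *$|E|\le\rho^{r_0}$, and $|\omega|,\max_S|k|\le1/\rho$;*
- *$\Phi,R,\mu_j$ and the cardinality of $\mathcal E$ are bounded, and (L) and (R3) hold uniformly;*
- *$|\partial_y\mu_j|,|h''|,|(h'')^{-1}|\le C_1$;*
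- *every $0<|\ell|\le K_0$ is $(\rho,t_0)$-non-resonant on the domain, where $t_0$ may depend on $\rho$.*

*Then for small $\rho$ there is a regular torus whose $\omega$ and $Q$ (on a fixed complex strip) are within $O(\rho)$ of those of the chart at $y=0$.*

*Proof.* Put $\rho_0=\rho$. At step $\nu$ we have a chart on $D(\rho_\nu)$ with the same bounds up to a factor $2$, and with $|E|\le\rho_\nu^{r_0+\nu}$. All $0<|\ell|\le K_\nu$ are $(\rho_\nu,t_0)$-non-resonant. Put $K=K_{\nu+1}=1/\rho_\nu$, and let $B$ denote powers of $K$ with exponent depending only on $d$.

*Measure estimate.* We claim that there are $b=b(d)\ge1$ and a real $y_*$, $|y_*|\le\rho_\nu^3$, at which
$$\operatorname{dist}(\omega\cdot\ell+f+f',\mathbb Z)\ge\rho_\nu^b\quad\text{for }K_\nu<|\ell|\le K,\quad f,f'\in\{0\}\cup\{\pm\mu_j\}_j.\tag{5.1}$$
If $K_0$ is large, each function $\omega\cdot\ell+f+f'$ has derivative at least $1$ in the direction of $h''(0)\ell$ on the ball $|y|\le\rho_\nu^3$. So it is within $\gamma$ of $\mathbb Z$ on a set of relative measure at most $B\gamma$.

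Let $D_0$ be a large power of $K$, and put $D_a=D_0^{5^a}$ for $a\le5$. The *rank* of $j$ at level $a$ is the dimension of the span of $\{p\in\mathcal V_K:|j\cdot p|<D_a\}$. It is nondecreasing in $a$. Call $j$ *$a$-stable* if its ranks at levels $a$ and $a+1$ agree. A rank jumps at most twice, so any two sites are both $a$-stable for some $a\le4$.

We divide the $a$-stable sites into at most $BD_a^2$ classes.

- Sites of $\mathcal E$ and sites of rank $2$ are singletons. The latter satisfy $|j|\le BD_a$.
- Sites of rank $1$ are classified by a spanning vector $p$ and the value of $j\cdot p$.
- Sites of rank $0$ form one class.

By Lemma 4.2, two functions $\mu_j$ in the same class differ by at most $B/D_{a+1}$ on the whole ball. The errors omitted in Section 4 are smaller than this if $r_0$ is large.

For each $a$ we impose the bound in (5.1) on one representative of each class, with four times that difference on the right. This removes relative measure at most $\sum_aBD_a^4/D_{a+1}<1$. The claim follows. Note that (5.1) implies (a), (b) and (c).

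*The step.* Move the origin to $y_*$ and put $\rho_{\nu+1}=\rho_\nu^{b+10}$. On $D(2\rho_{\nu+1})$ apply Lemma 3.1 with $Z=0$, $P=R+E$, and all admissible types with $|\ell|\le K$. Take $\delta=2^{-\nu-4}$ and $n_0=(b+10)(r_0+\nu+2)$. For $r_0\ge20(b+10)$ and small $\rho$,
$$\Theta\le C\rho_\nu^{-b}\big(\rho_{\nu+1}\rho_\nu^{-3}+\rho_\nu^{r_0}\rho_{\nu+1}^{-2}\big)\le\rho_\nu^2,\qquad\kappa\le\rho_\nu^{-1},\qquad\varepsilon\le3|E|.$$
Among the terms of $P'$ of degree at most $2$, those of type zero go into $\mathcal N$. The others belong to $\Pi P'$ or have weight larger than $K$. After one more shrinking by $\delta$, their sum is at most $\rho_{\nu+1}^{r_0+\nu+1}$.

By Cauchy's estimates, the changes of $\Phi,h,\mu_j,R$ and of their derivatives of order at most $4$ are $O(\rho_{\nu+1}^2)$. They are summable. The frequencies change, after a condition has been imposed, by less than half of its margin. This closes the induction and gives (R1) and (R3).

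For $\nu\ge1$, the weights in (5.1) satisfy $\rho_\nu^b\ge|\ell|^{-b(b+10)}$. This gives (R2). ∎

## 6. The resonant model

A *ladder* of length $n$ is a family $\Lambda$ of $3n+1$ points $j_0,\dots,j_n$, $a_1,\dots,a_n$, $b_1,\dots,b_n$ of the plane, with
$$j_l=j_{l-1}+d_l,\qquad b_l=j_{l-1}+d_l',\qquad a_l=j_l+d_l',\qquad d_l'=it_ld_l,\quad t_l\in\mathbb R.$$
Let $\mathcal R\subset\mathbb Z^\Lambda$ be generated by the *rungs* $\mathbf 1_{a_l}+\mathbf 1_{j_{l-1}}-\mathbf 1_{b_l}-\mathbf 1_{j_l}$. Each rung is a rectangle, so $\mathfrak m,\pi,\mathfrak e$ vanish on $\mathcal R$.

The *reference ladder* has $|j_0|=1$, $b_l=0$, and $a_l=d_l$ a unit vector orthogonal to $j_{l-1}$. Thus $|j_l|^2=l+1$.

**Lemma 6.1.** *For every $r$, there are ladders with rational points, arbitrarily close to the reference ladder, in which no two points are parallel and every $L\notin\mathcal R$ with $|L|\le r$ satisfies:*

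1. *$\pi(L)\cdot k\ne0$ for all $k\in\Lambda$;*
2. *$\mathfrak e(L)\ne|\pi(L)|^2$, unless $L\in\mathbf 1_k+\mathcal R$ for some $k$.*

*Proof.* These are finitely many polynomial conditions on $(j_0,d_l,t_l)$, so it suffices to show that none fails identically. Modulo $\mathcal R$, we may assume that $L$ vanishes on the $a_l$. The other points form a tree rooted at the origin, with edges $j_0,d_l,d_l'$. For an edge $e$, let $c_e$ be the sum of $L$ over the points beyond $e$. Then $\pi(L)=\sum c_ee$, which is not identically zero. Varying $j_0$ now gives (1) and non-parallelism.

The edges can be rescaled independently. Hence their scalar products are linearly independent functions, apart from $d_l\cdot d_l'=0$. The identity $\mathfrak e(L)=|\pi(L)|^2$ therefore forces three things:

- $c_e^2=c_e$ for every edge;
- $c_{e'}=c_ec_{e'}$ when $e'$ lies beyond $e$;
- $c_ec_{e'}=0$ for incomparable edges other than the pairs $\{d_l,d_l'\}$.

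So the edges with $c_e=1$ form a path from the origin, possibly ending in a fork $\{d_l,d_l'\}$. A path gives $L=\mathbf 1_{j_l}$ or $\mathbf 1_{b_l}$. A fork gives $L\in\mathbf 1_{a_l}+\mathcal R$. ∎

On $\mathbb C^\Lambda$ consider
$$\mathcal L=\sum_k\delta_k|\hat z_k|^2+Z_4(\hat z),\qquad Z_4=-\frac12\sum_k|\hat z_k|^4+4\operatorname{Re}\sum_l\hat z_{a_l}\hat z_{j_{l-1}}\overline{\hat z_{b_l}\hat z_{j_l}} .$$
This Hamiltonian does not depend on the position of the ladder. It is invariant under the group $\mathbb G\subset\mathbb T^\Lambda$ annihilated by $\mathcal R$. Put $\Lambda'=\Lambda\setminus\{j_1,\dots,j_{n-1}\}$. The elements of $\mathcal R$ supported in $\Lambda'$ are the multiples of the sum $L_0$ of all the rungs.

**Lemma 6.2.** *For odd $n\ge5$ there are real numbers $\delta_k$ and an invariant torus of $\mathcal L$ with the following properties.*

1. *Near the torus there are $\mathbb G$-equivariant analytic symplectic coordinates $(\theta,J)\in\mathbb T^{\Lambda'}\times\mathbb R^{\Lambda'}$, $z'\in\mathbb C^{\Lambda\setminus\Lambda'}$, in which it is $\{J=0,z'=0\}$ and*
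$$\mathcal L=h_{\mathcal L}(J)+\sum_{k\notin\Lambda'}\varpi_k(J)|z_k'|^2+O(|z'|^3),\qquad\det h_{\mathcal L}''(0)\ne0.$$
*Such coordinates persist, with analytic dependence, under small analytic $\mathbb G$-invariant perturbations.*
2. *With $\varpi_k=\partial_{J_k}h_{\mathcal L}$ for $k\in\Lambda'$, one has $\varpi(0)\cdot L\neq0$ whenever $0\ne L\in\mathcal R$ and $\sum_{k\notin\Lambda'}|L_k|\le2$.*
3. *On the torus $|\hat z_{a_l}|,|\hat z_{j_0}|\le2$ and, with an absolute constant $C$,*
$$\int\sum_{l\ge1}|\hat z_{j_l}|^2\,d\theta\le C/n,\qquad\max|\hat z_{j_n}|^2\ge1/2.$$

The proof is given in Appendix A.

## 7. Adding new sites

Fix a regular torus and $\eta>0$. We choose, in this order:

- a large odd $n$ and the torus of Lemma 6.2, and we put $n'=3n+1$, $A_0=3n'+s+10$;
- a large exponent $A$, and then a large integer $r$;
- a ladder as in Lemma 6.1 with $|a_l|\le2$, $l\le|j_l|^2\le l+2$ and $|b_l|^{s}\max|\hat z_{b_l}|\le1$; we multiply it by a common denominator $d_0$ to obtain $\Lambda^0=\{k_1,\dots,k_{n'}\}\subset\mathbb Z^2$;
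- an angle $\phi_0$ (below) and a vector $g$ (in Section 8).

Finally we let $X=1/\rho_\nu\to\infty$ along the charts of the given torus, and put $K=(\log X)^2$. A quantity is *negligible* if it is $O(X^{-C})$ for every $C$. All radii will be polynomial in $X$. Thus weights larger than $K$, and the errors omitted in Section 4, are negligible.

### 7.1 Choice of directions

Let $G$ and $G^w$ be the functions $\mathcal G$ and $\mathcal G^w$ of the given torus, with $K=\infty$. Call $v$ *good* if $|v\cdot p|\ge c|p|^{-2}$ for some $c>0$ and all $p\in\mathbb Z^2\setminus\{0\}$, and $\inf_w|G^w(v)|>0$. Since $G^w\to G$ as primitive $w$ tend to infinity, a good vector has $G(v)\neq0$.

**Lemma 7.1.** *Almost every direction is good.*

*Proof.* On the unit circle, each of $G$ and $G^w$ has the form $\sum_pc_p\sin^{-2}(\phi-\phi_p)-c_0$. Here $c_0>0$, and the $c_p\ge0$ decay exponentially.

Restrict to the closed set where the Diophantine bound holds with a fixed $c$. By dominated convergence, the series can be differentiated termwise along this set. Its first derivative therefore vanishes at non-isolated zeros, and its second derivative at all but countably many zeros. But the second derivative is positive unless all $c_p$ vanish, in which case there are no zeros. So all the zero sets are countable. We conclude using $G^w\to G$. ∎

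Almost every $\phi_0$ has the following properties, and we fix one.

- For all nonzero $w,p\in\mathbb Z^2$, the vector $e^{i\phi_0}w$ is good, and
$$|e^{i\phi_0}w\cdot p|\ge c(|w||p|)^{-2}.\tag{7.1}$$
- For all $w,w'\in\mathbb Z^2$ with $0\ne|w'|\ne|w|$, the vector $e^{i\phi_0}w+e^{-i\phi_0}w'$ is good, and is not parallel to any $e^{i\phi_0}k_\beta$.

We shall choose Gaussian primes $q_1,\dots,q_{n'+1}$, off the coordinate axes. Put $Y_0=X$ and $Y_\alpha=|q_\alpha|$. Put $\phi_\alpha=\arg(q_\alpha/(ik_\alpha))$ for $1\le\alpha\le n'$, and $\phi_{n'+1}=\arg q_{n'+1}$. We require
$$Y_\alpha^A/\log Y_\alpha\le Y_{\alpha+1}\le Y_\alpha^A,\qquad Y_\alpha^{-A_0}\le\phi_{\alpha+1}-\phi_\alpha\le2Y_\alpha^{-A_0}.\tag{7.2}$$
The sites $q_1,\dots,q_{n'}$ are the auxiliary modes. The ladder will be placed at $q_{n'+1}\Lambda^0$.

### 7.2 The inductive charts

For $0\le\alpha\le n'$ we construct a chart with $T=\{q_1,\dots,q_\alpha\}$ and radii
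$$\rho_S=c/X,\qquad\rho_{q_\beta}=cY_\beta^{-1-3\alpha},\qquad\rho=cY_\alpha^{-1-3\alpha}.$$
At level $\alpha$, the letter $B$ denotes any bound $CY_\alpha^{C'}$ with $C'$ independent of $A$. By taking $A$ large, it is an arbitrarily small power of $Y_{\alpha+1}$. The chart has the following properties.

**(A1)** $E$ is negligible, $|R|\le B$, and (L) holds with the original set $\mathcal E$. The following are bounded: $\Phi,\psi_j,\psi_j^-,\mu_j,\partial_\xi\mu_j,h''$, the Taylor coefficients of order $3$ and $4$ of $R$ in $z$, and $(h'')^{-1}$ at real points.

**(A2)** Every $0<|\ell|\le K$ is $(\gamma_\ell,Y_\alpha^3)$-non-resonant on the domain. Here $\gamma_\ell=c|\ell|^{-\tau}$ if $\ell|_S\ne0$. Otherwise $\gamma_\ell=cY_\beta^{-5/2}$, where $q_\beta$ is the first site in the support of $\ell$.

**(A3)** For $\alpha\ge1$, $Q_\alpha=Q_{\alpha-1}+c_\alpha z_{q_\alpha}+o(|z_{q_\alpha}|+|\bar z_{q_\alpha}|)$. Here $c_\alpha$ is bounded and rotation invariant, and $|c_\alpha|\to1$ at real points.

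For large $X$, the bounds listed in (A1) and the constants in (A2) depend only on the given torus and on $\alpha$. In particular they are independent of $r$. Level $0$ is provided by Definition 2.3.

**Lemma 7.2.** *Assume (7.2) and (A1)–(A3) up to level $\alpha$.*

*(i) Let $|v\cdot p|\ge c|p|^{-C}$ for all $p\in\mathbb Z^2$ with $0<|p|\le K^2$. Assume that $v$ makes an angle at least $c$ with each line $\mathbb Re^{i\phi_0}k_\beta$, $\beta\le\alpha$. Then $|v\cdot p|\ge1/B$ on $\mathcal V_K$, and $\mathcal G(v)=O(1)$. If moreover $v=v_0+O(1/X)$ with $v_0$ fixed and good, then $\mathcal G(v)\to G(v_0)$ and $\mathcal G^w(v)\to G^w(v_0)$, uniformly in $w$.*

*(ii) Let $\alpha=n'$ and $v=e^{i\phi_{n'+1}}k_\beta$. Then $|v\cdot p|\ge1/B$ on $\mathcal V_K$. At real points with $I_{q_\beta}=O(Y_\beta^{-2A_0})$,*
$$\mathcal G(v)=G(e^{i\phi_0}k_\beta)+\Xi_\beta+o(1),\qquad\Xi_\beta:=\frac{2M_0I_{q_\beta}}{|k_\beta|^2\sin^2(\phi_{n'+1}-\phi_\beta)}.$$
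*The same formula relates $\mathcal G^w$ to $G^w$, uniformly in $w$, with $\Xi_\beta$ either present or omitted.*

*Proof.* For weights supported in $S$, $V_\ell$ is within $O(1/X)$ of its value for the given torus. These weights and the last term of (4.2) give the bound $O(1)$ and the limits $G$, $G^w$, by dominated convergence.

If $q_\beta$ is the last auxiliary site in the support of $\ell$, then
$$|V_\ell|\le C(|z_{q_\beta}|+|\bar z_{q_\beta}|)e^{-c|\ell|},\qquad\pi(\ell)=\ell_{q_\beta}q_\beta+p',\qquad|p'|\le CKY_{\beta-1}.$$
So $\pi(\ell)$ is asymptotically orthogonal to $e^{i\phi_0}k_\beta$. These terms contribute $o(1)$, except for the distinguished $\beta$ in (ii).

In that case, $v$ makes the angle $\phi_{n'+1}-\phi_\beta\asymp Y_\beta^{-A_0}$ with the line $\mathbb Riq_\beta$. If $p'\ne0$, the angle between the lines spanned by $\pi(\ell)$ and $q_\beta$ is at least $c/(KY_\beta^2)$, because $q_\beta$ is primitive. Such terms contribute $O(I_{q_\beta}Y_\beta^5)=o(1)$.

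By (A3), the part of $V$ with $p'=0$ is $2c_\beta z_{q_\beta}\langle\bar Q\rangle+\text{c.c.}+o(|z_{q_\beta}|)$. It has $\sum|V_\ell|^2=(8M_0+o(1))I_{q_\beta}$, which gives $\Xi_\beta$. ∎

### 7.3 Small divisors

At level $\alpha$, write $\zeta=q_{\alpha+1}$ and $Y=|\zeta|$. The new sites are $\Lambda=\zeta\Lambda^0$ if $\alpha=n'$, and $\Lambda=\{\zeta\}$ otherwise. In the latter case we put $\mathcal R=0$ and $Z_4=-\frac12|\hat z|^4$, and replace $r$ by $K$. The conclusions of Lemma 6.1 are then trivial.

Lemmas 7.2 and 4.1 give
$$|k\cdot p|\ge Y/B,\qquad\mu_k=\mathcal G(k)+O(BY^{-3})=O(BY^{-2})\qquad(k\in\Lambda,\ p\in\mathcal V_K).\tag{7.3}$$
Move $\Lambda$ into $T$, adding $\sum_\Lambda\Omega_kI_k$ to $h$. Give $z_\Lambda$ and $z$ a radius $1/B$, small enough that the dependence of the divisors on $I_\Lambda$ can be ignored. Types are now written $(\ell,L,m)$, with $|\ell|\le K$ and $|L|\le r$.

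By Lemma 6.1(2) and (7.3), if $L\notin\mathcal R$ then
$$\big|\mathfrak e(L)-|\pi(\ell+L)|^2\big|\ge Y/B,\quad\text{unless }L\in\mathbf 1_k+\mathcal R\text{ for some }k\text{ and }\pi(\ell)=0.\tag{7.4}$$
Call an admissible type *exceptional* if $\ell=0$ and $\mathfrak e(L+m)=0$. Put $\gamma_0=1$.

**Lemma 7.3.** *One can choose $\zeta$ satisfying (7.2) so that every non-exceptional admissible type has divisor at least $\gamma_\ell/2$ in modulus. If $\alpha<n'$ there are no exceptional types. If $\alpha=n'$, they have either $m=0$ and $L\in\mathcal R$, or $|m|=2$ and $L\notin\mathcal R$.*

*Proof.* The divisor is $\omega\cdot\ell+\mathfrak e(L+m)+\mu\cdot m+O(BY^{-2})$. If $L\in\mathcal R$, use (A2).

Let $L\notin\mathcal R$, and write $\pi(L)=\lambda\zeta$, $\mathfrak e(L)=e|\zeta|^2$ and $p=\pi(\ell)$. Since $\lambda\ne0$, momentum conservation excludes $m=0$. If $|m|=1$, the divisor is large by (7.4). Up to sign, the remaining case is
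$$m=\sigma\mathbf 1_j-\mathbf 1_{j'},\qquad\sigma=\pm1,\qquad j'=\lambda\zeta+d,\qquad d:=p+\sigma j.$$
We may assume that
$$\mathfrak e(L+m)=e|\zeta|^2+\sigma|j|^2-|\lambda\zeta+d|^2=c_1,\qquad c_1\in\mathbb Z,\quad|c_1|\le B.\tag{7.5}$$

By Lemma 4.1, $|\mu_j|\le Y_\alpha^{-4}$ outside at most $B$ lines $c_0+\mathbb Zw$, with $w$ primitive and $|c_0|,|w|\le B$. If $j$ and $j'$ avoid these lines, the claim follows from (a) when $\ell\neq0$, and from $c_1\ne0$ when $\ell=0$.

By symmetry, suppose that $j=c_0+tw$. There are at most $B$ choices of the data $\ell,L,\sigma,c_0,c_1,w$. Put $Y_*=Y_\alpha^A$. Discard the $\zeta$ for which $|\lambda\zeta\cdot w|$ or $|\lambda\zeta\cdot iw|$ is at most $Y_*^{0.9}$. For the others, (7.5) forces $|t|\le BY_*^{1.1}$.

Equation (7.5) defines a quadric in $(\zeta,t)\in\mathbb R^3$, since it contains the mixed term $-2\sigma t\,w\cdot\lambda\zeta$. If the quadric is absolutely irreducible, (P) shows that at most $BY_*^{1.7}$ values of $\zeta$ occur, and we discard them. Otherwise it is a union of planes. For a plane that is not real, or does not involve $t$, we discard one line of values of $\zeta$.

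In all we have discarded at most $BY_*^{1.9}$ values. By (HL), at least $Y_*^2/B$ primes satisfy (7.2), so we can choose $\zeta$.

It remains to treat a real plane $t=t(\zeta)$ on which (7.5) holds identically. Moving $\zeta$ with $t$ fixed gives $e=|\lambda|^2$. Hence $L\in\mathbf 1_k+\mathcal R$ with $k=\lambda\zeta$, and
$$\sigma|d-p|^2-2k\cdot d-|d|^2=c_1.$$
Differentiating shows that $d$ is orthogonal to every direction of $k$ along which $t$ is constant. If $t$ is constant, then $d=0$ and $j'=k$, which is not a normal site.

Otherwise $d$ runs through the line $\mathbb Rw$, and $d=0$ gives $c_1=\sigma|p|^2$. For $\sigma=1$ we get $d\cdot(k+p)=0$ identically, which is false. For $\sigma=-1$ we get $(j-p)\cdot(j'-p)=0$. Thus $j=p+t_1w$ and $j'=p+t_2iw$, with $|t_1|,|t_2|\ge Y_*^{0.9}/B$. Moreover $\mathfrak m(\ell)=1$. Up to $O(BY^{-2})$, the divisor is the expression in (c), and (A2) applies.

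Finally, for a single site, an exceptional type would have $j+j'=2\zeta$ and $|j|^2+|j'|^2=2|\zeta|^2$. This forces $j=\zeta$, which is impossible. ∎

### 7.4 The normal form

**Lemma 7.4.** *Multiply each $\rho_{q_\beta}$, $\beta\le\alpha$, by $Y_\beta^{-3}$. On a domain of radius $1/B$ in $(z_\Lambda,z)$ there is an equivariant symplectic map $\mathrm{id}+O(B\|(z_\Lambda,z)\|^2)$ which brings the Hamiltonian to the form $\mathcal N+P$, up to a negligible error, where:*

1. *$P=O(B\|(z_\Lambda,z)\|^3)$, and its terms of degree at most $2$ in $z$ with $|L|\le r$ are of type zero or exceptional;*
2. *the Taylor coefficients of order $3$ and $4$ of $P$ in $(z_\Lambda,z)$ are bounded as in (A1);*
3. *for $k\in\Lambda$, $\psi_k=c_k+O(B/Y)$ with $c_k$ rotation invariant. At real points $|c_k|=1+O(B/Y)$, and the quartic part of $P|_{z=0}$ is $Z_4((c_kz_k)_k)$, up to coefficients $O(B/Y)$.*

*Proof.* Set $E$ aside and apply Lemma 3.1 to $R$, with the non-exceptional types and $n_0=\lceil\log X\rceil$. Since $\Theta\le B\rho$, a radius $\rho=1/B$ gives $\kappa\Theta\le1/X$. This proves (1).

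For (2) we use Remark 3.2, so it suffices to bound $\chi_3$. No cubic term has $\ell=0$, by gauge invariance. Terms with $\ell|_S\ne0$ have divisors at least $c|\ell|^{-\tau}$. Any other term contains a factor $z_{q_\beta}$ or $\bar z_{q_\beta}$ and has divisor at least $cY_\beta^{-5/2}$. The reduction of $\rho_{q_\beta}$ compensates for this divisor.

For (3), Lemma 4.1 and condition (a) give $\psi_k=c_k+O(B/Y)$. Symplecticity gives $\langle|\psi_k|^2-|\psi_k^-|^2\rangle=1$, hence the claim on $|c_k|$.

Expand $u|_{x=0,z=0}=Q+U_1+U_2+U_3+\dots$ in powers of $z_\Lambda$. By (1), the set $z=0$ is invariant to this order, so we can insert the expansion in (2.1). The coefficient of weight $(\ell,L)$ is multiplied by $\mathfrak e(L)-|\pi(\ell+L)|^2$, and all other terms are $O(B)$. So every coefficient to which (7.4) applies is $O(B/Y)$. Up to such errors,
$$U_1=\sum c_kz_k,\qquad U_2=\sum I_kU_{2,k}.$$
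Since $M=M|_{z_\Lambda=0}+\sum I_k$, we also have $\langle Q\bar U_2+\bar QU_2\rangle=O(B/Y)$.

Now take the cubic terms of (2.1) with $\ell=0$ and $L\in\mathbf 1_k+\mathcal R$. Let $P_4$ be the quartic part of $P|_{z=0}$. The linear part of the equation gives $c_k\partial_{\bar z_k}P_4+O(B/Y)$. In the nonlinearity, $VU_3$ and $Q^2\bar U_3$ contribute $O(B/Y)$, by (7.4) and $\langle V\rangle=0$. The terms containing $U_2$ contribute $O(B/Y)$, by the preceding paragraph. What remains is the corresponding part of
$$\big(U_1\bar U_1-2\textstyle\sum I_{k'}\big)U_1.$$
The only nonzero elements of $\mathcal R$ of length at most $4$ are the rungs and their negatives. Hence this part is $\partial Z_4/\partial\overline{\hat z_k}$ evaluated at $(c_{k'}z_{k'})_{k'}$, up to $O(B/Y)$. ∎

**Closing the induction.** Let $\alpha<n'$. Put the terms of type zero and of degree at most $2$ in $z$ into $\mathcal N$, and restrict $z_\zeta$ and $z$ to the radius $cY^{-4-3\alpha}$. The frequencies change by $O(BY^{-8})$, and the $\psi_j$ by $o(1)$. At real points the new Hessian is $\operatorname{diag}(h'',-1)+o(1)$, by Lemma 7.4(3) and (7.3). The derivative $\partial_{I_\zeta}\mu_j$ is a quartic coefficient of $P$, up to $o(1)$. Thus Lemma 7.4 and Cauchy's estimates give (A1) and (A3). Lemma 7.3 gives (b).

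We check (a) and (c) for a weight $(\ell,L)$, in a form that also applies when $\alpha=n'$.

Condition (a) is inherited if $\ell\ne0$. If $\ell=0$, it concerns the number
$$\mu_\Lambda\cdot L.\tag{7.6}$$
Condition (c) is inherited if $L\in\mathcal R$. Otherwise it follows from (7.4), unless $L\in\mathbf 1_k+\mathcal R$ and $\pi(\ell)=0$. In that case $j=k+tw$ with $|t|\ge Y^3$. For $p\in\mathcal V_K$ we have $j\cdot p=k\cdot p$ if $p\perp w$, and $|j\cdot p|\ge Y^2$ otherwise. The same holds for $j'$ and $iw$. By Lemma 4.1, the expression in (c) equals
$$\omega\cdot\ell+\mu_\Lambda\cdot(L-\mathbf 1_k)+\mathcal G^w(k)+o(Y^{-2}).\tag{7.7}$$
If $\ell\ne0$, use (a).

For a single site and $\ell=0$, both (7.6) and (7.7) are at least $cY^{-2}$ in modulus. This follows from Lemma 7.2(i), because $ie^{i\phi_0}k_{\alpha+1}$ is good and no two points of $\Lambda^0$ are orthogonal. So (A2) holds at level $\alpha+1$.

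## 8. Construction of the new torus

We now prove Proposition 2.5. Let $\alpha=n'$, $N=|\zeta|$ and $\Lambda=\zeta\Lambda^0$, and put
$$\epsilon=\epsilon_0(d_0N)^{-s},\qquad\epsilon_0^2=8\eta^{-2}n^{-s}.$$
We take $A$ so large that $B\le N^{\min(1,s-1)/100}$ for each of the finitely many bounds $B$ that occur.

**Step 1: the exceptional sites.** Consider an exceptional type with $m=\sigma\mathbf 1_j+\sigma'\mathbf 1_{j'}\neq0$, where $\sigma,\sigma'=\pm1$. Define $\lambda,e$ as in Lemma 7.3. Since $\mathfrak m(L)$ is even, Lemma 6.1 gives $e\ne\pm|\lambda|^2$.

*Case $\sigma=-\sigma'$.* Then $2j\cdot\lambda\zeta=c_2|\zeta|^2$ with an integer $c_2\ne0$. Hence $\zeta$ divides $j\bar\lambda\bar\zeta$. As $\zeta$ is a split prime with $|\zeta|>|\lambda|$, it divides $j$. So $j=\zeta j^0$, where $j^0$ lies on one of finitely many fixed lattice lines $c_0+\mathbb Zw$. These lines avoid $0$, and by Lemma 6.1(1) they are not parallel to any $k_\beta$.

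The vector $v=j/N$ satisfies $|v\cdot p|\ge c|p|^{-8}$ for $0<|p|\le K^2$. Indeed, write $j^0=c_0+tw$, and apply (7.1) to $w$ if $|t|\ge C|p|^3$, and to $j^0$ otherwise.

*Case $\sigma=\sigma'$.* Then $j+j'=-\sigma\lambda\zeta$ and $|j-j'|^2=(-2\sigma e-|\lambda|^2)|\zeta|^2$. So $j-j'$ equals $w'\zeta$ or $w'\bar\zeta$, where $w'$ lies in a fixed finite set and $|w'|\ne|\lambda|$.

In both cases, the choice of $\phi_0$ gives the following alternative for $j$, and likewise for $j'$. Either Lemma 7.2(i) applies uniformly to $j/N$, or $j=tk$ with $k\in\Lambda$ and $t$ in a fixed finite subset of $\mathbb Q\setminus\{0,1\}$. Put $\mathbf c(j)=0$ in the first situation and $\mathbf c(j)=t^{-2}\mathbf 1_k$ in the second. By Lemma 4.1 and the homogeneity of $\mathcal G$, the divisor is
$$\mu_\Lambda\cdot\tilde L+O(N^{-2}),\qquad\tilde L=L+\sigma\mathbf c(j)+\sigma'\mathbf c(j').\tag{8.1}$$
There are finitely many vectors $\tilde L$.

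We claim that none of them lies in the real span of $\mathcal R$. Otherwise $\mathfrak m,\pi,\mathfrak e$ vanish on $\tilde L$, as they do on $L+m$.

- If $\mathbf c(j)=\mathbf c(j')=0$, this contradicts $\pi(L)\ne0$.
- If exactly one of them is nonzero, $\mathfrak m$ gives $t^{-2}\in\{0,2\}$, which is impossible.
- If $j=tk$ and $j'=t'k'$ with $k\ne k'$, then $\pi$ gives $t^{-2}=t$, so $t=1$.
- If $k=k'$, the three relations give $\sigma(t-1)=-\sigma'(t'-1)$ and $\sigma(t^2-1)=-\sigma'(t'^2-1)$. Hence $t=t'$ and $\sigma=-\sigma'$, so $m=0$.

This proves the claim.

**Step 2: tuning.** The vector $(1,\dots,1)$ is orthogonal to $\mathcal R$. So there is $g\in\mathbb R^\Lambda$, orthogonal to $\mathcal R$ and with positive entries, such that $g\cdot\tilde L\ne0$ for all the $\tilde L$, and $g\cdot L\ne0$ for all $L\notin\mathcal R$ with $|L|\le r$. Replace $g$ by a large multiple.

At $y=0$, use the numbers $\Xi_\beta$ as coordinates in place of the $I_{q_\beta}$. By Lemma 7.2(ii),
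$$N^2\mu_{\zeta k_\beta}=G(e^{i\phi_0}k_\beta)+\Xi_\beta+o(1),$$
uniformly for $\Xi$ in compact subsets of $(0,\infty)^{n'}$. Since $N^2\epsilon^2\to0$, Brouwer's theorem gives a real point $\xi^*$, with $I_{q_\beta}^*\asymp Y_\beta^{-2A_0}$, at which
$$\mu_k(\xi^*)=N^{-2}g_k+\epsilon^2\delta_k\qquad(k\in\Lambda).\tag{8.2}$$

The constant in (8.1) does not depend on $g$. So all exceptional divisors with $m\ne0$ are at least $2N^{-2}$ in modulus at $\xi^*$. They are $O(BN^{-2})$ on the whole domain. By Cauchy's estimate they remain at least $N^{-2}$ for $|\xi-\xi^*|\le1/B$. We pass to angle-action variables at the sites $q_\beta$, and write $y=\xi-\xi^*$.

**Step 3: removing the exceptional terms.** Start from Lemma 7.4, and restrict $z_\Lambda$ to the radius $N^{-(1+s)/2}$ and $z$ to the radius $N^{-2s}$. Move the terms with $|L|>r$ into the error. Let $Z$ be the remaining part of $P$ that is independent of $z$. Its weights lie in $\mathcal R$, and $Z=O(B|z_\Lambda|^4)$. The rest of $P$ is $O(B|z_\Lambda|^2\|z\|^2+B\|z\|^3)$.

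Apply Lemma 3.1 to the exceptional types with $m\ne0$, with $\gamma=N^{-2}$ and $n_0=\lceil\log X\rceil$. This is possible because $\Theta\le BN^{1-s}$. The generators are quadratic in $z$, of order at least $2$ in $z_\Lambda$, and of exceptional type. Consequently:

- no terms of degree at most $2$ in $z$ are created, except quadratic ones with $\ell=0$ and $\mathfrak e(L+m)=0$;
- the set $z=0$ is fixed pointwise, and the $\psi_j$ change by $o(1)$;
- the coefficients of $I_kz_j\bar z_j$ are unchanged.

On $|z_\Lambda|\le C\epsilon$ we obtain
$$h(\xi)+\sum_{k\in\Lambda}\Omega_kI_k+Z+\sum_j\big(\Omega_j+W_j(\xi,z_\Lambda)\big)z_j\bar z_j+R+O(N^{-cr}),\tag{8.3}$$
where $c=c(s)>0$ and $R=O(\|z\|^3)$. The $W_j$ are $\mathbb G$-invariant. Their quadratic parts in $z_\Lambda$ are bounded by Lemma 7.4(2), and their higher order parts are $o(\epsilon^2)$ by Cauchy's estimate. Hence $|W_j|\le C\epsilon^2$, with $C$ independent of $r$.

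**Step 4: the model torus.** Put $y=\epsilon^2\tilde y$ and $\epsilon\hat z_k=z_kc_k/|c_k|$, with $c_k$ evaluated at $\xi^*$. By (8.2) and Lemma 7.4(3), the first three terms of (8.3) equal
$$\text{const}+\omega(\xi^*)\cdot y+\sum_{k\in\Lambda}(|k|^2+N^{-2}g_k)I_k+\epsilon^4\big(\tfrac12h''(\xi^*)\tilde y\cdot\tilde y+\mathcal L(\hat z)+o(1)\big).$$
The sum over $\Lambda$ generates a subgroup of $\mathbb G$. The term $o(1)$ is analytic, $\mathbb G$-invariant and independent of the old angles.

Apply Lemma 6.2(1), with $\tilde y$ as a parameter and with the $J$ normalized as action integrals minus fixed constants. The coordinates extend to a symplectic map by a shift $o(1)$ of the old angles. Now undo the scaling. The sites of $\Lambda'$ become angle-action sites. The sites $j_1,\dots,j_{n-1}$ become normal again, and we add them to $\mathcal E$.

The dependence of $W_j$ on $z'$ goes into $R$. At $z'=0$, $W_j$ depends on the angles only through $L_0\cdot\theta$, whose frequency is $\epsilon^2(\varpi\cdot L_0+o(1))\asymp\epsilon^2$ in modulus. Thus a generator $\sum\chi_jz_j\bar z_j$, with $\chi_j=O(1)$, replaces $W_j$ by its average, up to terms of degree at least $3$. Its flow multiplies $\psi_j$ by $e^{i\chi_j}$. Since $\chi_j$ is translation invariant, (L) is preserved.

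**Step 5: application of the KAM theorem.** Restrict to $D(\rho)$ with $\rho=N^{-10s}$. The Hessian is $\operatorname{diag}(h''(\xi^*),h_{\mathcal L}''(0))+o(1)$. The derivatives of the normal frequencies are bounded, by (A1), Lemma 6.2 and Cauchy's estimate for $W_j$. So the constant $C_1$ in Proposition 5.1 is independent of $r$, and so is the number of angles. We now fix $r\ge K_0+4$ so large that the error in (8.3) is at most $\rho^{r_0}$.

It remains to check that the weights of length at most $K_0$ are $(\rho,N^3)$-non-resonant. The final frequencies differ by $O(\epsilon^2)=o(N^{-2})$ from those of Section 7.3 at $\xi^*$. In a type, we count the normal sites $j_1,\dots,j_{n-1}$ as part of $L$. There are three cases.

- Suppose $\ell=0$, $m=0$ and $L\in\mathcal R$. Then the quantity in (a) or (b) is $\epsilon^2(\varpi(0)\cdot L+o(1))$, and Lemma 6.2(2) applies.
- The other cases of (b) follow from Lemma 7.3 and Step 2.
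- The other cases of (a) and (c) were reduced to (7.6) and (7.7) with $\ell=0$. The first is $N^{-2}(g\cdot L+o(1))$, with $g\cdot L\ne0$. The second is $N^{-2}(G^w(e^{i\phi_0}k_\beta)+o(1))$, possibly plus $N^{-2}\Xi_\beta$. It is at least $cN^{-2}$ in modulus, because $e^{i\phi_0}k_\beta$ is good and $\Xi_\beta$ is large.

Proposition 5.1 gives a regular torus $(S',Q',\omega')$, with $\omega'|_S\to\omega$ as $X\to\infty$.

**Step 6: Sobolev norms.** A function that is analytic and $O(\varepsilon)$ on a fixed strip, with sites of size $O(Y)$, defines an element of $H^s$ of norm $O(\varepsilon Y^s)$. So the site $q_\beta$ contributes $O(Y_\beta^{s-A_0})$. The corrections to $\sum c_kz_k$ contribute $O(BN^s(\epsilon/N+\epsilon^2))$, and the KAM correction contributes $O(\rho N^s)$. All these tend to zero, as does the shift of the angles. Therefore, uniformly in the angles,
$$\mathbf Q'(\varphi,\theta)=\mathbf Q(\varphi)+\epsilon\sum_{k\in\Lambda}\hat z_k(\theta)e^{ik\cdot x}+o(1)\quad\text{in }H^s,$$
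where $\hat z(\theta)$ is the torus of Lemma 6.2.

The middle term tends to zero in $H^{s-\eta}$, which proves (1). By Lemma 6.2(3) and the choice of the ladder, the mean of its squared $H^s$ norm is at most
$$C_s\epsilon_0^2(n+n^{s-1})=8C_s\eta^{-2}(n^{1-s}+n^{-1}).$$
This is less than $\eta^2/2$ for large $n$, which proves (2). At some point of the torus, the mode $j_n$ alone contributes at least $\epsilon_0^2n^s/2=4\eta^{-2}$ to the squared norm. This proves (3). ∎

## 9. Proof of the main results

The mass is constant on a regular torus. By gauge equivariance, the solutions of (1.1) on it are
$$u(t)=\mathbf Q\big(\varphi-(\omega+2M(1,\dots,1))t\big).\tag{9.1}$$
They have the same Sobolev norms as $\mathbf Q(\varphi-\omega t)$.

**Proof of Theorem 1.2.** Apply Proposition 2.5, with $\eta$ small, to a small plane wave from Example 2.4. The linear flow with frequency $\omega'$ is minimal, so (2) and (3) give the claim. ∎

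**Proof of Theorem 1.3.** Let $\mathcal F$ be the closure in $H^s$ of the union of all regular tori. It is invariant and contains $0$. For each integer $p$, consider the data in $\mathcal F$ such that $\|u(t)\|_{H^s}>p$ for some $t>p$. This set is open. It is dense by Proposition 2.5(2), (3) and minimality.

The data with $\|u(t)-u(0)\|_{H^s}<1/p$ for some $t>p$ also form an open set, which contains all regular tori. The same statements hold for negative times. As in [H], Baire's theorem concludes the proof. ∎

**Proof of Theorem 1.1.** Start from a plane wave $\mathbf Q_0$ of norm less than $\delta/2$. Apply Proposition 2.5 repeatedly, with parameters $\eta_p$ satisfying $\sum\eta_p<\delta/2$, to obtain tori $(S_p,Q_p,\omega_p)$. Regard all the $\mathbf Q_p$ as functions on the compact group $\mathbb T^{S_\infty}$, where $S_\infty=\bigcup S_p$.

By (1), they converge uniformly in every $H^{s'}$, $s'<s$, to a continuous map $\mathbf Q_\infty$. The frequencies converge componentwise to some $\omega_\infty$. We choose each $\eta_p$ so small, in terms of the previous tori, that two more properties hold.

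- The limit $\omega_\infty$ is rationally independent. For this we keep $\omega\cdot\ell$ away from $0$ for all nonzero $\ell\in\mathbb Z^{S_p}$ with $|\ell|\le p$, from step $p$ on.
- For every $p$, some finite Fourier projection of $\mathbf Q_\infty$ has $H^s$ norm greater than $1/\eta_p$ on a nonempty open set $O_p$. This follows from (3) and (1).

The solutions $\mathbf Q_p(\varphi+\omega_pt)$ converge in $H^{s'}$, locally uniformly in time, to $\mathbf Q_\infty(\varphi+\omega_\infty t)$. Taking $s'>1$ shows that the limit solves (2.1). Hence (9.1), with $\mathbf Q_\infty$ and $\omega_\infty$, gives solutions of (1.1). They are almost periodic in every $H^{s'}$, $s'<s$.

By (2), $\mathbf Q_p\to\mathbf Q_\infty$ also in $L^2(\mathbb T^{S_\infty};H^s)$, and the limit has norm less than $\delta$. Let $\mathbb P$ be the image of Haar measure under $\mathbf Q_\infty$. It is a probability measure on $H^s$, and it is invariant by (9.1) and uniqueness of solutions.

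By minimality, every orbit $\varphi-\omega_\infty t$ visits each $O_p$ at arbitrarily large positive and negative times. This gives the first half of (1.2). The second half follows from Poincaré's recurrence theorem in the separable space $H^s$. ∎

## Appendix A. Proof of Lemma 6.2

**Reduction.** Put $x_l=\hat z_{j_l}$ and $\Sigma_l=\sum_{l'\ge l}|x_{l'}|^2$. Given constants $\mathsf B_l>0$, the group $\mathbb G$ is generated by the first integrals
$$\Sigma_0,\qquad P_l=|\hat z_{a_l}|^2+\Sigma_l,\qquad\beta_l=|\hat z_{b_l}|^2-\Sigma_l-\mathsf B_l .$$
We work near $\Sigma_0=1$ and $\beta_l=0$, with $P_l=4$ for odd $l$ and $P_l=2$ for even $l$. The modes $a_l,b_l$ do not vanish there, and a symplectic change of variables absorbs their phases into the $x_l$.

We use parameters $t,\Delta,\mathsf B_1\ge1$ and $\varepsilon$, the last one tending to zero. Set
$$\delta_{b_l}=\mathsf B_l,\qquad\delta_{j_0}=-\Delta,\qquad4\sqrt{\mathsf B_l}=\delta_{j_l}=10^l/\varepsilon\ \ (l\ge2\text{ even}),\qquad4\sqrt{\mathsf B_l}=t/\varepsilon\ \ (l\ge3\text{ odd}),$$
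and let the other $\delta_k$ vanish. For fixed $t>0$, and up to a constant, $\mathcal L=\varepsilon^{-1}\mathcal L_0+\mathcal L_1+O(\varepsilon)$, where
$$\mathcal L_0=\sum_{l\ge2\text{ even}}\operatorname{Re}\,\bar x_l\Big(10^lx_l+10^l\sqrt{P_l-\Sigma_l}\,x_{l-1}+t\sqrt{P_{l+1}-\Sigma_{l+1}}\,x_{l+1}\Big),$$
$$\begin{aligned}\mathcal L_1={}&4\sqrt{(P_1-\Sigma_1)(\mathsf B_1+\beta_1+\Sigma_1)}\operatorname{Re}(x_0\bar x_1)-\Delta|x_0|^2\\&-\tfrac12\sum|x_l|^4-\tfrac12\sum\big((P_l-\Sigma_l)^2+(\beta_l+\Sigma_l)^2\big).\end{aligned}$$

**The slow manifold.** Let $\mathcal S$ be the set where $x_l$ and the parenthesis in $\mathcal L_0$ vanish for all even $l\ge2$. Then $\mathcal L_0$ vanishes to second order on $\mathcal S$. On $\mathcal S$, the odd $x_l$ are real multiples of $x_n$. So $\mathcal S$ is symplectic, and after reduction it has canonical coordinates $\Sigma=\Sigma_1\in(0,1)$ and $\vartheta=\arg(x_n\bar x_0)$. Moreover $|x_n|^2=\Sigma(1+O(t^2))$.

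At $t=0$, the frequencies of $\mathcal L_0$ normal to $\mathcal S$ are $10^l(1\pm\sqrt{3-\Sigma})/2$, with $l$ even. They are nonzero and have distinct moduli, uniformly in $\Sigma$. Hence they remain real, with the same properties, for $0\le t\le t_1$ if $t_1$ is small.

**The slow motion.** On $\mathcal S$,
$$\mathcal L_1=\Delta(\Sigma-1)+\mathsf T(\Sigma)+\Gamma\,\mathsf b(\Sigma)\cos\vartheta,\qquad\mathsf b=F\sqrt{\Sigma(1-\Sigma)} .$$
Here $\Gamma=c_n\sqrt{\mathsf B_1}\,t^{(n-1)/2}$ with $c_n\ne0$, the function $\mathsf T$ is independent of $\Delta$ and $\mathsf B_1$, and
$$F=\sqrt{(4-\Sigma)(1+\Sigma/\mathsf B_1)}\,\Big(\frac{4-\Sigma}{2-\Sigma}\Big)^{(n-1)/4}(1+O(t^2)).$$
For small $t_1$ we have $n/100\le F'/F\le n$.

Put $\Sigma_*=1-1/(4n)$. The level curve through $(\Sigma_*,\pi/2)$ is
$$\mathsf a/\mathsf b=(\Gamma/\Delta)\cos\vartheta,\qquad\mathsf a=\Sigma_*-\Sigma+\big(\mathsf T(\Sigma_*)-\mathsf T(\Sigma)\big)/\Delta .$$
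The bounds on $F'/F$ give $(\Sigma_*-\Sigma)\mathsf b'/\mathsf b\ge-1/2$ on $(0,1)$. Fix $\Delta$ large. Then $\mathsf a/\mathsf b$ has negative derivative and decreases from $+\infty$ to $-\infty$. So the level curve is an analytic graph over $\vartheta$, for all $t\in[0,t_1]$ and $\mathsf B_1\ge1$.

Let $h_1$ be $\mathcal L_1|_{\mathcal S}$ in action variables near the corresponding torus, the first integrals included. Its Hessian determinant at this torus is analytic in $t$. At $t=0$, $h_1$ is $-\frac12\sum_{k\in\Lambda'}|\hat z_k|^4$ plus an affine function of the actions. So the determinant vanishes for only finitely many $t$.

As $|\Gamma|\to\infty$, the maximum of $\Sigma$ on the curve tends to $1$. The time spent in $d\Sigma$ is proportional to $(\mathsf b^2-\Delta^2\mathsf a^2/\Gamma^2)^{-1/2}d\Sigma$. This density converges to $1/\mathsf b$ in $L^1$, because $\mathsf b^2$ has simple zeros. Since $F'/F\ge n/100$, the mean of $\Sigma$ for the normalized limit density is at most $C/n$.

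Fix $\mathsf B_1$ large, and then $t\in[t_1/2,t_1]$ with $\det h_1''\ne0$. The slow torus satisfies (3), with room to spare.

**Persistence.** Near the slow torus, choose equivariant analytic Darboux coordinates $(\theta,J,z')$ such that $\mathcal S=\{z'=0\}$, the variables $(\theta,J)$ are angle-action variables for $\mathcal L_1|_{\mathcal S}$, the variables $z'$ are $\mathbb G$-invariant, and the quadratic part of $\mathcal L_0$ is diagonal.

The normal frequencies of $\mathcal L_0$ are nonzero and have distinct moduli. So finitely many Lie transforms remove the linear and the non-diagonal quadratic terms in $z'$, to any prescribed order in $\varepsilon$. After adjusting the angle-action variables,
$$\mathcal L=h_\varepsilon(J)+\varepsilon^{-1}\sum_k\lambda_{k,\varepsilon}(\theta,J)|z_k'|^2+O(\varepsilon^{-1}|z'|^3+\varepsilon^{30}),\qquad h_\varepsilon=h_1+O(\varepsilon).$$

Modulo $\mathbb G$ there is only one angle. The periodic orbit of the truncated reduced system has normal multipliers $\exp(\pm i(\alpha_k/\varepsilon+\alpha_k'+o(1)))$, where the $\alpha_k$ are nonzero and have distinct moduli. The product of the pairwise differences of the multipliers is therefore a nonzero trigonometric polynomial in $1/\varepsilon$, up to $o(1)$. Along some sequence $\varepsilon\to0$, the multipliers converge to pairwise distinct limits, necessarily different from $\pm1$.

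Apply the implicit function theorem to the return map on $|z'|\le\varepsilon^5$, for complex values of the energy and of the first integrals within $\varepsilon^2$ of the chosen ones. It gives periodic orbits of the full reduced system, at distance $O(\varepsilon^{20})$ from the truncated ones. Their energy $h_{\mathcal L}$, as a function of the actions, is $h_\varepsilon+O(\varepsilon^{10})$. By Cauchy's estimate, $h_{\mathcal L}''\to h_1''$. We fix a small $\varepsilon$ in the sequence. Then $\det h_{\mathcal L}''\neq0$, and (3) holds.

The lifts of these orbits fill an invariant symplectic manifold, on which we take angle-action variables. The normal multipliers are simple and lie on the unit circle. Floquet's theorem therefore gives the normal form in (1), and the simplicity of the multipliers gives (2).

The group $\mathbb G$ projects isomorphically onto $\{L_0\cdot\theta=0\}\subset\mathbb T^{\Lambda'}$. So we can label the angles by $\Lambda'$, and multiply each $z_k'$ by a character of $\theta$, in such a way that $\mathbb G$ acts on the site $k$ as it did originally. The last steps use only the implicit function theorem and simple eigenvalues. They therefore persist, analytically, under small invariant perturbations. ∎
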